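\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\tX}{\widetilde{X}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\newcommand{\CExt}{\mathcal{E}\mathit{xt}}

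\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Ulrich sheaves on symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Ulrich sheaves on projective equivariant compactifications of complex symmetric spaces, for every polarization that is torsion on the open orbit. This covers all polarizations on compactifications of reductive groups and on varieties of complete quadrics. The method also applies to horospherical varieties.
\end{abstract}

\maketitle

\section{Introduction}

A nonzero coherent sheaf on an $n$-dimensional variety $X\subset\PP^N$ is \emph{Ulrich} if its direct image under a finite linear projection $X\to\PP^n$ is a trivial bundle. On a smooth variety it is then locally free. Such a sheaf expresses a power of the Chow form of $X$ as the determinant of a matrix of linear forms~\cite{ES03}. It also forces the cone of cohomology tables of $X$ to be that of $\PP^n$~\cite{ES11}.

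Eisenbud and Schreyer asked whether Ulrich sheaves always exist. They do on curves and Veronese varieties~\cite{ES03}, on complete intersections~\cite{HUB}, and on generic determinantal varieties~\cite{BRW}. Coskun and Nuer recently proved existence on any Cohen--Macaulay variety once the polarization is replaced by a large multiple (see~\cite[\S1]{BMM}). For a prescribed polarization, Anghel~\cite{An} and Lopez~\cite{Lo} found smooth complex counterexamples. It remains to understand which varieties have Ulrich sheaves in all their embeddings.

Varieties with a large group of automorphisms are natural candidates, and so far they have mostly been studied through irreducible equivariant bundles. These suffice for Grassmannians~\cite{CM}. However, Fonarev~\cite{Fo} showed that they fail on most isotropic Grassmannians, and the same happens on most other homogeneous varieties~\cite{CCHMW,LP,FN}. We use the group in a different way, and this allows us to treat varieties that are not homogeneous.

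Let a connected complex reductive group $\sG$ act on a projective variety $X$ with a dense orbit $\sG/\sH$. The variety is \emph{symmetric} if $\sH^\circ=(\sG^\theta)^\circ$ for an involution $\theta$ of $\sG$. It is \emph{horospherical} if $\sH$ contains a maximal unipotent subgroup. Our main result is the first part of the following statement.

\begin{theorem*}
Let $L$ be a very ample line bundle on a complex projective variety $X$. Then $X$ carries an Ulrich sheaf with respect to $L$ in each of the following cases.
\begin{enumerate}
\item The variety $X$ is symmetric, and $L$ is torsion on the open orbit.
\item The variety $X$ is horospherical.
\end{enumerate}
\end{theorem*}

The condition on $L$ in~(1) is vacuous when $\Pic(\sG/\sH)$ is finite, which is the case unless the symmetric space has a factor of Hermitian type. Thus \emph{every} polarization is allowed on every projective $\sG\times\sG$-equivariant compactification of $\sG$. The same holds for the varieties of complete quadrics and complete skew forms~\cite{DP}, and for all smooth symmetric varieties of Picard rank one. Part~(2) is easier. Besides flag varieties, and so the isotropic Grassmannians of~\cite{Fo}, it includes toric varieties and odd symplectic Grassmannians.

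The starting point is that in characteristic $p$ the Frobenius direct image of an Ulrich sheaf for $L^p$ is Ulrich for $L$. Pine~\cite{Pi} used this for surfaces, and an asymptotic version appears in~\cite{IMW}. The Frobenius morphism itself rarely lifts to characteristic zero. We show that it suffices to lift a multiple of its graph as a sheaf on $X\times\PP^N$, and we obtain such lifts from Lusztig's quantum Frobenius map. Two steps are needed. First, any elements of the quantized coordinate ring of $\sG$ can be replaced by commuting matrices. Second, a resolution of a symmetric variety is a component of the fixed locus of an anti-involution on a compactification of $\sG$, and a sign argument shows that its structure sheaf can be quantized.

Section~\ref{sec:prel} contains the criterion for the existence of Ulrich sheaves. The commuting matrices are constructed in Section~\ref{sec:quantum}. Sections~\ref{sec:horo} and~\ref{sec:sym} deal with horospherical and symmetric varieties respectively.

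\section{Preliminaries}
\label{sec:prel}

It is convenient to allow $L$ to be any ample and globally generated line bundle on an integral projective variety $X$ of dimension $n\geq1$.

\begin{definition}
A nonzero coherent sheaf $\CE$ on $X$ is \emph{Ulrich} if $H^\bullet(X,\CE\otimes L^{-k})=0$ for $k=1,\ldots,n$.
\end{definition}

If $g\colon X'\to X$ is finite and surjective, then $g_*$ takes Ulrich sheaves for $g^*L$ to Ulrich sheaves for $L$. We may therefore pass to finite covers. We may also work with complexes.

\begin{lemma}
\label{lm:complex}
If $\CU\in D^b(X)$ satisfies $H^\bullet(X,\CU\otimes L^{-k})=0$ for $k=1,\ldots,n$, then its nonzero cohomology sheaves are Ulrich.
\end{lemma}
\begin{proof}
Let $f\colon X\to\PP^n$ be finite with $f^*\CO(1)=L$. By Beilinson's theorem, $f_*\CU$ is a sum of shifts of $\CO$. The functor $f_*$ is exact, so it takes each cohomology sheaf of $\CU$ to a trivial bundle.
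\end{proof}

The next statement combines King's semistability criterion~\cite{Ki} for the Kronecker quiver with the determinantal description of semi-invariants~\cite{DW}. It holds in any characteristic.

\begin{theorem}
\label{thm:king}
Let $H$ and $H'$ be vector spaces of the same finite dimension over an algebraically closed field, and let $\Gamma$ be a linear space of maps $H\to H'$. Assume that $\dim\Gamma S\geq\dim S$ for all subspaces $S\subset H$. Then $\Gamma\otimes\Mat_r$ contains an isomorphism $H^{\oplus r}\to H'^{\oplus r}$ for some $r\geq1$.
\end{theorem}

\subsection{Multiplication maps}

Let $V\neq0$ be a vector bundle on $Q=(\PP^1)^n$ over an infinite field. For $a\in\ZZ^n$ let $i(a)$ be the number of negative coordinates of $a$. In twists, an integer $w$ stands for $(w,\ldots,w)$.

We say that $V$ is \emph{$w$-bounded} if, whenever all $|a_j|\geq w$, the only cohomology group of $V(a)$ is
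\[
H(a)=H^{i(a)}(Q,V(a)).
\]
Every bundle is $w$-bounded for large $w$. Indeed, a left resolution by sums of line bundles gives the vanishing in degrees above $i(a)$, and Serre duality gives the rest. Only $n+1$ terms of the resolution are involved, so for a bundle defined over $\QQ$ one value of $w$ works modulo all large primes.

A set $\Phi$ of maps $V\to V(w)$ is \emph{transitive} if the images of any nonzero vector of the generic fibre span that fibre. Given $\Phi$, let $\Gamma(u)$ be the space of maps $V\to V(u)$ spanned by $H^0(\CO(u))$ and $\Phi\cdot H^0(\CO(u-w))$. Finally, for a subspace $S$ of a finite-dimensional space $H\neq0$, put
\[
\delta(S)=\frac{\dim S}{\dim H},\qquad o(S)=\frac{\dim S}{\codim S}\in[0,\infty].
\]

\begin{lemma}
\label{lm:expand}
Given $n$, $w$ and $\varepsilon>0$, there is $\gamma>0$ such that the following holds for $m\geq m_0(n,w,\varepsilon)$. Let $V$ be $w$-bounded and $\Phi$ transitive. Let $a,b\in\ZZ^n$ satisfy
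\[
a_jb_j>0,\qquad |a_j|,\ |b_j|,\ b_j-a_j\in[\varepsilon m,\,m/\varepsilon]\qquad\text{for all }j.
\]
If $S\subset H(a)$ and $T\subset H(b)$ are subspaces with $\Gamma(b-a)S\subset T$, then $o(T)\geq(1+\gamma)\,o(S)$.
\end{lemma}
\begin{proof}
We use induction on $n$. For $n=0$, transitivity shows that $S=0$ or $T$ is the whole space. Let $n\geq1$. Serre duality replaces $(V,a,b,S,T)$ by $(V^*\otimes\omega_Q,-b,-a,T^\perp,S^\perp)$ and $\Phi$ by its transpose. This preserves both the hypotheses and the conclusion, so we may assume that $a_1>0$.

Write $a=(a_1,a')$, and consider the derived direct image of $V(0,a')$ on the first factor. It is the sum of its shifted cohomology sheaves. By $w$-boundedness, it is a shift of a single vector bundle $\CE=\bigoplus_{i=1}^R\CO(e_i)$ with $|e_i+1|\leq w$. Hence $H(a)=H^0(\CE(a_1))$, and the restriction of $V$ to the generic fibre of $Q\to\PP^1$ is $w$-bounded.

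Let $S^g$ be the span of $S$ in the generic fibre of $\CE$, and put $r=\dim S^g$. The space $S$ projects injectively to the sections of some $r$ summands of $\CE(a_1)$. So $\dim S\leq r(a_1+w)$ and $\codim S\geq(R-r)(a_1-w)$, which gives
\begin{equation}
\label{eq:generic}
o(S^g)\geq\kappa\,o(S),\qquad\text{where }\kappa=\frac{\varepsilon m-w}{\varepsilon m+w}.
\end{equation}
Let $x,y$ be coordinates on $\PP^1$, with $x$ vanishing at a general point. Evaluation at that point shows that $\dim(xS+yS)\geq\dim S+r$. Iterating, we get
\begin{equation}
\label{eq:pencil}
\delta\bigl(H^0(\PP^1,\CO(u))\,S\bigr)\geq(1-\tau)\,\delta(S)+\tau\,\delta(S^g),\qquad
\tau=\frac{uR}{h^0(\CE(a_1+u))}.
\end{equation}
In particular, multiplication by all forms of a given degree on one factor changes $o$ by a factor of at least $\kappa$. This holds for every factor and for all twists between $a$ and $b$; for a negative coordinate it follows by duality.

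We may now assume that $0<o(S)<\infty$. Put $z=\kappa^no(S)$ and
\[
S_1=\Gamma(w,b'-a')\,S\subset H(a_1+w,b').
\]
We have just seen that $o(S_1)\geq z$. The induction hypothesis on the generic fibre, together with~\eqref{eq:generic}, gives $o(S_1^g)\geq z'=(1+\gamma')z$, where $\gamma'$ is the constant for $n-1$. Apply~\eqref{eq:pencil} to $S_1$ with $u=b_1-a_1-w$. For large $m$ we have $\tau\geq\varepsilon^2/2$, and
\[
\delta(T)\geq(1-\tau)\frac{z}{1+z}+\tau\frac{z'}{1+z'}.
\]
Thus $o(T)$ is at least the average of $z$ and $z'$ with weights proportional to $(1-\tau)/(1+z)$ and $\tau/(1+z')$. The normalized weight of $z'$ is at least $\tau/(1+\gamma')$, so
\[
o(T)\geq\Bigl(1+\frac{\varepsilon^2\gamma'}{2(1+\gamma')}\Bigr)\kappa^n\,o(S).
\]
Since $\kappa\to1$ as $m\to\infty$, the lemma follows.
\end{proof}

\subsection{A criterion}

For a prime $p$, let $\zeta$ be a primitive $p$-th root of unity, and put $\Lambda=\ZZ_p[\zeta]$ and $\pi=1-\zeta$, so that $\Lambda/\pi=\FF_p$. We spread out varieties defined over $\QQ$ once and for all. For large $p$ this gives a model $X_\Lambda$ with special fibre $X_p$. The Frobenius morphism of $X_p$ is denoted by $F$.

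Assume that $X$ and $L$ are defined over $\QQ$, and that $X$ is geometrically integral and Cohen--Macaulay. Fix sections $s_0,\ldots,s_N\in H^0(X,L^d)$ over $\QQ$ defining a morphism $s\colon X\to\PP^N$ that is birational onto its image.

\begin{definition}
\label{def:lift}
A \emph{matrix lift} at $p$ consists of $\Lambda$-flat coherent sheaves $\CK_j$ on $X_\Lambda$, for $j\geq0$, and pairwise commuting maps $y_0,\ldots,y_N\colon\CK_j\to\CK_{j+1}$, with the following property. For some $\ell\geq1$ there are isomorphisms
\[
\CK_j/\pi\simeq(F_*L^{dj})^{\oplus\ell}
\]
under which $y_i$ becomes an upper triangular matrix of sections of $L^d$, with all diagonal entries equal to $s_i$.
\end{definition}

\begin{proposition}
\label{prop:crit}
If matrix lifts exist at all large primes, then $X_\CC$ carries an Ulrich sheaf with respect to $L$.
\end{proposition}

The first three steps below prove a form of the Coskun--Nuer theorem. We need one that is uniform in the characteristic and produces a complex on the ambient space. The covering $(\PP^1)^n\to\PP^n$ is used as in~\cite{ES09,IMW,Pi}.

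\begin{proof}
\emph{Step 1.} After a general linear change of coordinates, $s_0,\ldots,s_n$ define a finite flat map $f\colon X\to\PP^n$. We may also assume that its branch divisor has no component in common with that of the Galois covering $q\colon Q\to Q/S_n=\PP^n$. Since $\PP^n$ is simply connected, the two function fields are linearly disjoint. So $X\times_{\PP^n}Q$ is geometrically integral, and its function field is spanned over that of $Q$ by the monomials in the $s_i$ of any large degree $w$. Put
\[
V_k=q^*f_*L^{-k},\qquad k=1,\ldots,n.
\]
We can fix $w$ such that, over $\overline\FF_p$ for all large $p$, each $V_k$ is $w$-bounded and the monomials of degree $w$ form a transitive set of maps $V_k\to V_k(w)$.

\emph{Step 2.} For $z\in\mathbb{R}^n$ put $P_z(t)=\prod_j(z_j-t)$. Let $x=(\frac32,\frac52,\ldots,n+\frac12)$, and fix a small rational $c>0$. Comparing signs at $t=x_j$ and $t=j+1$, we find that
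\[
P_x-cP_{(1,\ldots,n)}=(1-c)P_{x'},\qquad\text{where }x_j<x'_j<j+1.
\]
The map $z\mapsto(P_z(1),\ldots,P_z(n))$ is a local diffeomorphism at $x'$. Choose $x^0,\ldots,x^n$ close to $x'$ whose images are the vertices of a simplex with the image of $x'$ in its interior. Then the linear system
\[
\sum_i\beta_i=1-c,\qquad\sum_i\beta_iP_{x^i}(k)=P_x(k)\quad(k=1,\ldots,n)
\]
has a unique solution, and this solution is positive.

Take a large prime $p=dm+1$, and put $a=\lfloor mx\rfloor$ and $b^i=\lfloor mx^i\rfloor$. As $m\to\infty$, the number $m^{-n}\chi(V_k(\lfloor mz\rfloor-km))$ tends to $\rank(V_k)P_z(k)$. So the system still has a positive rational solution when the values $P_z(k)$ are replaced by these Euler characteristics. Clearing denominators, we obtain positive integers $\alpha,\beta_0,\ldots,\beta_n$ with
\begin{equation}
\label{eq:chi}
\alpha\neq\sum_i\beta_i,\qquad
\alpha\,\chi(V_k(a-km))=\sum_i\beta_i\,\chi(V_k(b^i-km))\quad(k=1,\ldots,n).
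\end{equation}

\emph{Step 3.} We work over $\overline\FF_p$. Consider matrices $\varphi$ with entries in the spaces $\Gamma(b^i-a)$, regarded as polynomials in $s_0,\ldots,s_N$ and the coordinates of $Q$. For every $k$ such a matrix defines a map
\begin{equation}
\label{eq:phi}
V_k(a-km)^{\oplus\alpha}\to\bigoplus_iV_k(b^i-km)^{\oplus\beta_i}.
\end{equation}
Both sides have cohomology in degree $k-1$ only, and the dimensions agree by~\eqref{eq:chi}.

Let $S$ be a subspace of the cohomology of the source, and let $S_0\subset H(a-km)$ be the sum of its $\alpha$ projections. Then $\delta(S_0)\geq\delta(S)$. The images of $S$ under all $\varphi$ span $\bigoplus_i(\Gamma(b^i-a)S_0)^{\oplus\beta_i}$. By Lemma~\ref{lm:expand}, this subspace has $\delta\geq\delta(S_0)$, so Theorem~\ref{thm:king} applies. After multiplying $\alpha$ and all $\beta_i$ by a common integer, we conclude that for general $\varphi$ the map~\eqref{eq:phi} is an isomorphism on cohomology for all $k=1,\ldots,n$.

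\emph{Step 4.} Let $P\subset\PP^N$ be the domain of the projection to $\PP^n$. Extend $\Lambda$ by a finite unramified extension, and lift the coefficients of $\varphi$ arbitrarily. We get a two-term complex $\CO(a)^{\oplus\alpha}\to\bigoplus\CO(b^i)^{\oplus\beta_i}$ on $P\times_{\PP^n}Q$ over $\Lambda$. Its direct image $\CW$ on $P$ is a complex of vector bundles of nonzero virtual rank.

By Nakayama's lemma, the $\CO_{X_\Lambda}[y_0,\ldots,y_N]$-module $\bigoplus\CK_j$ is generated by $\CK_0$. It defines a $\Lambda$-flat coherent sheaf $\CK$ on $X_\Lambda\times\PP^N$ whose reduction is an iterated extension of $\ell$ copies of $(F,s)_*\CO_{X_p}$. The support of $\CK$ is proper over $\Lambda$, so it lies in $X_\Lambda\times P$. Put
\[
\CU=R\,\mathrm{pr}_{X*}(\CK\otimes\mathrm{pr}_P^*\CW).
\]
The derived reduction of $\CU$ is an iterated extension of $\ell$ copies of $F_*s^*\CW$. We have $F^*L^{-k}=L^{-k}\otimes f^*\CO(-km)$. Hence the cohomology of $F_*s^*\CW\otimes L^{-k}$ is that of the complex~\eqref{eq:phi}, which is zero. By Nakayama's lemma, $H^\bullet(X_\Lambda,\CU\otimes L^{-k})=0$ for $k=1,\ldots,n$.

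The reduction of $\CU$ has nonzero rank, hence a nonzero Hilbert polynomial, so the generic fibre of $\CU$ is nonzero. Embed the fraction field of $\Lambda$ in $\CC$ and apply Lemma~\ref{lm:complex}.
\end{proof}

Normal symmetric and horospherical varieties are spherical. They therefore have rational singularities and are Cohen--Macaulay~\cite{Ti}. To identify their integral models we use the following observation.

\begin{remark}
\label{rem:lattice}
Let $\sG$ be a split reductive group, and let $\sG\to X$ be a dominant morphism over $\QQ$ along which $L$ is trivialized. For large $p$ the fibre $X_p$ is integral and is dominated by $\sG_p$. So $H^0(X_{\ZZ_p},L^j)$ is the intersection of $H^0(X_{\QQ_p},L^j)$ with $\ZZ_p[\sG]$. For $j\gg0$ its reduction is $H^0(X_p,L^j)$. The same applies, for the same primes, after a twist by any line bundle on $X_{\ZZ_p}$ trivialized on $\sG$.
\end{remark}

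\section{Quantized coordinate rings}
\label{sec:quantum}

From now on $\sG$ is a product of a torus and a simply connected semisimple group, with its split $\ZZ$-form, and $p$ is large. Let $\sU$ be a maximal unipotent subgroup. A finite set $\Pi$ of dominant weights is \emph{saturated} if it contains every dominant weight lying below one of its elements. We denote by $\CC[\sG]_\Pi$ the span of the matrix coefficients of the irreducible representations $V^\lambda$ with $\lambda\in\Pi$, and by $\ZZ[\sG]_\Pi$ its intersection with $\ZZ[\sG]$.

Let $A$ be Lusztig's quantized coordinate ring of $\sG$ over $\Lambda$, with parameter $\zeta$. It is a Hopf algebra, free over $\Lambda$, and $A/\pi=\FF_p[\sG]$. We write $\Delta(a)=a_1\otimes a_2$, omitting the summation sign, and denote the counit by $\epsilon$. The following facts are standard; see \cite[Chapters 29, 32, 35]{Lu93}, \cite{Lu09} and~\cite{DL}.

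\begin{enumerate}
\item[(Q1)] For saturated $\Pi$, the elements of $A$ that generate a comodule with all dominant weights in $\Pi$ form a subcoalgebra $A_\Pi$. It is spanned by a finite part of the dual canonical basis, and $A_\Pi/\pi=\ZZ[\sG]_\Pi\otimes\FF_p$.

\item[(Q2)] Let $C_\lambda\subset A$ be the space of highest weight vectors of weight $\lambda$ for right translations. It is dual to the Weyl module, and its reduction is $\ZZ[\sG]^\sU_\lambda\otimes\FF_p$. One has $C_\lambda C_\mu\subset C_{\lambda+\mu}$ and $\Delta(C_\lambda)\subset A\otimes C_\lambda$.

\item[(Q3)] The quantum Frobenius map is a Hopf algebra embedding $\Fr\colon\Lambda[\sG]\to A$ with central image. It multiplies weights by $p$ and reduces to $f\mapsto f^p$.

\item[(Q4)] The $R$-matrix defines a bilinear form $\rr$ on $A$ such that
\begin{gather*}
\rr(a_1,b_1)\,a_2b_2=b_1a_1\,\rr(a_2,b_2),\\
\rr(ab,c)=\rr(a,c_1)\,\rr(b,c_2),\qquad\rr(a,bc)=\rr(a_1,c)\,\rr(a_2,b).
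\end{gather*}
It is congruent to $\epsilon\otimes\epsilon$ modulo $\pi$, and it equals $\epsilon\otimes\epsilon$ if either argument is in the image of $\Fr$. For $a\in C_\lambda$ and $b\in C_\mu$ one has $b_1a_1\,\rr(a_2,b_2)=\zeta^{(\lambda,\mu)}ba$, where $(\ ,\ )$ is a $\ZZ/p$-valued bilinear form on weights.
\end{enumerate}

The last assertions of (Q4) can be read off the product formula for the $R$-matrix. Up to units, the coefficient of $F_\beta^{(k)}\otimes E_\beta^{(k)}$ is $(\zeta_\beta-\zeta_\beta^{-1})^k[k]_\beta!$. It is divisible by $\pi$ for $k>0$ and vanishes for $k\geq p$, while the divided powers with $0<k<p$ kill Frobenius twists.

For any finite set $\Pi$ of dominant weights put $C_\Pi=\bigoplus_{\lambda\in\Pi}C_\lambda$.

\begin{proposition}
\label{prop:commute}
Let $\Sigma$ be one of the modules $A_\Pi$ or $C_\Pi$, and let $x_0,\ldots,x_N\in\Sigma$. For some $\ell\geq1$ there are pairwise commuting matrices $y_0,\ldots,y_N\in\Mat_\ell(A)$ with entries in $\Sigma$ such that, modulo $\pi$, each $y_i$ is upper triangular with all diagonal entries equal to $x_i$.
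\end{proposition}

The construction is a variant of the braided tensor product~\cite{Ma}. It takes the place of the generalized Clifford algebras used in~\cite{HUB}.

\begin{proof}
Define operators on $A$ by
\[
\mm(a)f=af,\qquad\rho(a)f=f_1\,\rr(a,f_2),\qquad\rho'(a)f=\rr(f_1,a)\,f_2.
\]
By (Q4), $\mm$, $\rho$ and $\rho'$ are representations of $A$ by $\Fr(\Lambda[\sG])$-linear operators, and
\begin{equation}
\label{eq:exchange}
\rho(a)\mm(b)=\mm(b_1)\rho(a_1)\,\rr(a_2,b_2),\qquad
\rho'(b)\mm(a)=\rr(a_1,b_1)\,\mm(a_2)\rho'(b_2).
\end{equation}

Let $B$ be the $\pi$-adic completion of $A/\Fr(\ker\epsilon)A$, taken modulo torsion. All three representations descend to $B$. The algebra $B/\pi$ is a quotient of the coordinate ring of the Frobenius kernel of $\sG_p$, which is finite and local. Thus $B$ is free of finite rank, and it is nonzero because it has a counit. Modulo $\pi$, the operators $\rho(a)$ and $\rho'(a)$ are the scalar $\epsilon(a)$. In a suitable basis, every $\mm(a)$ is upper triangular modulo $\pi$ with diagonal entries $\epsilon(a)$.

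Consider the algebra homomorphisms $\psi,\psi'\colon A\to\End B\otimes A\otimes\End B$ given by
\[
\psi(a)=\rho(a_1)\otimes a_2\otimes\mm(a_3),\qquad
\psi'(b)=\mm(b_1)\otimes b_2\otimes\rho'(b_3).
\]
Their images commute. Indeed, by~\eqref{eq:exchange} and (Q4),
\begin{align*}
\psi(a)\psi'(b)
&=\mm(b_1)\rho(a_1)\otimes\rr(a_2,b_2)\,a_3b_3\otimes\mm(a_4)\rho'(b_4)\\
&=\mm(b_1)\rho(a_1)\otimes b_2a_2\otimes\rr(a_3,b_3)\,\mm(a_4)\rho'(b_4)
=\psi'(b)\psi(a).
\end{align*}
For $a\in A_\Pi$, the matrices $\psi(a)$ and $\psi'(a)$ have entries in $A_\Pi$. Modulo $\pi$ they are upper triangular with diagonal entries $a$.

Now argue by induction on $N$. Given suitable $y_0,\ldots,y_{N-1}\in\Mat_\ell(A)$, apply $\psi$ to each of their entries, and let $y_N$ be the block diagonal matrix with $\ell$ blocks $\psi'(x_N)$. This settles the case $\Sigma=A_\Pi$.

For $\Sigma=C_\Pi$, replace the second copy of $B$ by the group algebra of the weight lattice modulo $p$. It carries the operators $u_\lambda e^\nu=e^{\nu+\lambda}$ and $u'_\mu e^\nu=\zeta^{(\nu,\mu)}e^\nu$. These are simultaneously unitriangular modulo $\pi$ in a suitable basis, and $u'_\mu u_\lambda=\zeta^{(\lambda,\mu)}u_\lambda u'_\mu$. Define homomorphisms on $\bigoplus_\lambda C_\lambda$ by
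\[
\psi(a)=\rho(a_1)\otimes a_2\otimes u_\lambda,\qquad
\psi'(b)=\mm(b_1)\otimes b_2\otimes u'_\mu\qquad(a\in C_\lambda,\ b\in C_\mu).
\]
The same computation and the last formula in (Q4) show that their images commute, and the induction is unchanged.
\end{proof}

\section{Horospherical varieties}
\label{sec:horo}

Here the section ring already has a quantization inside $A$, so the criterion applies directly.

\begin{proposition}
A projective horospherical variety $X$ carries an Ulrich sheaf with respect to every ample and globally generated line bundle $L$.
\end{proposition}
\begin{proof}
We may assume that $X$ is normal and that $\sG$ is as in Section~\ref{sec:quantum}. Then $L$ can be linearized. Pull sections back along the orbit map of a $\sU$-fixed point of the open orbit. The module $\CC[\sG]^\sU$ is multiplicity free, so
\[
H^0(X,L^j)=\bigoplus_{\lambda\in\Pi_j}\CC[\sG]^\sU_\lambda
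\]
for finite sets $\Pi_j$ with $\Pi_i+\Pi_j\subset\Pi_{i+j}$. In particular, $X$ and $L$ are defined over $\QQ$.

Choose $d$ such that $L^d$ is very ample, and let $s_0,\ldots,s_N$ be a rational basis of its sections. By Remark~\ref{rem:lattice} and (Q3), the section ring of $X_\Lambda$ acts through $\Fr$ on $\bigoplus_{k\geq0}C_{\Pi_{dj+pk}}$. By (Q2), the reduction of this module agrees with $\bigoplus_kH^0(X_p,L^{dj+pk})$ in large degrees. The module therefore defines a $\Lambda$-flat coherent sheaf $\CK'_j$ with reduction $F_*L^{dj}$.

Lift the reductions of the $s_i$ to $C_{\Pi_d}$ and apply Proposition~\ref{prop:commute}. The resulting matrices act by left multiplication and define maps between the sheaves $\CK_j=(\CK'_j)^{\oplus\ell}$, since the image of $\Fr$ is central. This is a matrix lift, and Proposition~\ref{prop:crit} applies.
\end{proof}

\section{Symmetric varieties}
\label{sec:sym}

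We now turn to the main part of the theorem.

\begin{proposition}
\label{prop:sym}
Let $X$ be a projective symmetric variety, and let $L$ be an ample and globally generated line bundle that is torsion on the open orbit. Then $X$ carries an Ulrich sheaf with respect to $L$.
\end{proposition}

\subsection{Reduction to a fixed locus}

We may take $\sG=\sZ\times\sG'$, where $\sZ$ is a torus and $\sG'$ is simply connected. Discarding factors that act trivially, we may assume that $\theta$ inverts $\sZ$ and fixes no simple factor pointwise. After composing the action of $\sZ$ with squaring, the stabilizer $\sH$ contains
\[
\sK=\sG^\theta=\sZ[2]\times\sG'^\theta
\]
as a subgroup of finite index. Replace $X$ by its normalization in $\CC(\sG/\sK)$.

The group $\sG'^\theta$ is connected by Steinberg's theorem, so its character group $\Pic(\sG/\sK)$ has no torsion. Thus $L=\CO(D_X)$ for a divisor $D_X$ supported on the boundary.

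We choose the pinning of $\sG$ so that $\theta$ is a diagram automorphism composed with sign changes of the Chevalley generators. Then $\theta$ is defined over $\ZZ$, and the same formulas define a Hopf involution of $A$ commuting with $\Fr$. The module $\CC[\sG/\sK]$ is multiplicity free, so all its submodules are defined over $\QQ$. Hence so are $X$ and $L$.

Put $\sigma(g)=\theta(g)^{-1}$. The map $g\sK\mapsto g\sigma(g)$ identifies $\sG/\sK$ with a connected component of the fixed locus $\sG^\sigma$~\cite{Ri}.

We recall the description of invariant valuations, see~\cite{Vu,Ti}. Let $\mathfrak s\subset\mathfrak t$ be the rational cocharacter spaces of a maximal $\theta$-split torus and of a maximal torus containing it, and let $W$ be the Weyl group. For integral $\eta\in\mathfrak t$, let $v_\eta$ be the order along the arc $g\eta(t)h$ in $\sG$, for general $g$ and $h$. For integral $\eta\in\mathfrak s$, let $v'_\eta$ be the order along the arc $g\eta(t)\sK$. Extend both definitions to rational $\eta$ by homogeneity.
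\begin{itemize}
\item The $v_\eta$ are the $\sG\times\sG$-invariant valuations of $\CC(\sG)$, and the $v'_\eta$ are the $\sG$-invariant valuations of $\CC(\sG/\sK)$. In both cases, two cocharacters give the same valuation if and only if they are $W$-conjugate.
\item On a nonzero matrix coefficient of $V^\lambda$ the valuation $v_\eta$ equals $\min_{\mu\in W\lambda}\langle\mu,\eta\rangle$. So does $v'_\eta$, if the coefficient is right $\sK$-invariant.
\item On a smooth toroidal compactification of $\sG$ the boundary has simple normal crossings, and $v_\eta$ is determined by its values on the boundary components.
\end{itemize}
The arc $g\eta(t)\sK$ maps to $g\eta(t)^2\sigma(g)$. So for a Cartier divisor $E$ supported on the boundary of an equivariant compactification of $\sG$, we have
\begin{equation}
\label{eq:val}
v'_\eta\bigl(E|_{\overline{\sG/\sK}}\bigr)=v_{2\eta}(E).
\end{equation}

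\begin{lemma}
\label{lm:geometry}
There is a smooth projective toroidal compactification $Y$ of $\sG$ to which $\sigma$ extends, such that the closure $\tX\subset Y$ of $\sG/\sK$ has the following properties.
\begin{enumerate}
\item It is a connected component of $Y^\sigma$, hence smooth, and the identity of $\sG/\sK$ extends to a morphism $\nu\colon\tX\to X$.
\item For some $d>0$ and some boundary divisor $E$ on $Y$, one has $\CO(E)|_{\tX}\simeq\nu^*L^d$. The system $|E|$ has no base points and embeds $\sG$.
\item The normal bundle $\CN$ of $\tX$ satisfies $\det\CN\simeq\CO(E')|_{\tX}$ for some boundary divisor $E'$ on $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
The space $H^0(X,\CO(D_X))$ consists of the $\sK$-invariant matrix coefficients of some representation $V=\bigoplus_{\lambda\in\Xi}V^\lambda$. Since $L$ is ample and globally generated, $\sG\to\mathsf{PGL}(V)$ has finite kernel. Let $Y_0$ be the normalization in $\CC(\sG)$ of the closure of the image in $\PP(\End V)$. The hyperplane bundle is canonically trivial on $\sG$, so it gives an ample boundary divisor $E_0$ on $Y_0$. By global generation, for $\eta\in\mathfrak s$ we have
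\begin{equation}
\label{eq:support}
v_\eta(E_0)=-\min_{\mu\in W\Xi}\langle\mu,\eta\rangle=v'_\eta(D_X).
\end{equation}

A sufficiently fine $\sigma$-stable smooth projective fan gives $Y\to Y_0$. We keep the notation $E_0$ for the pullback. By~\eqref{eq:val} and~\eqref{eq:support}, the spaces $H^0(\tX,\CO(jE_0))$ and $H^0(X,\CO(2jD_X))$ are cut out in $\CC[\sG/\sK]$ by the same inequalities on invariant valuations, so they coincide. The base point free divisor $E_0|_{\tX}$ therefore defines a morphism $\nu\colon\tX\to X$ with $\nu^*L^2=\CO(E_0)|_{\tX}$. This proves~(1), and~(2) holds with $E$ a large multiple of $E_0$.

Let us prove~(3). Over $\sG/\sK$, the bundle $\CN$ is homogeneous with fibre $\operatorname{Lie}\sK$, so its determinant is trivial there. It is thus enough to show that every boundary component $D'$ of $\tX$ is the restriction of a boundary component of $Y$.

At a general point of $D'$, we can choose local equations $t_D$ of the boundary components $D$ of $Y$ that are permuted by $\sigma$. (If $\sigma D=D$, take an eigenvector. Its eigenvalue is $1$, since $\tX\not\subset D$.) Complete them to a coordinate system in which $\sigma$ is linear. Taking one $t_D$ from each $\sigma$-orbit, we get part of a coordinate system on $\tX$. Hence exactly one orbit $\{D,\sigma D\}$ passes through our point, and $D'$ has multiplicity one in $D|_{\tX}$.

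Let $v'_\eta$ be the valuation of $D'$. By~\eqref{eq:val}, $v_{2\eta}$ equals $1$ on $D$ and $\sigma D$, and $0$ on the other boundary components. So $D$ determines $W\eta$, and hence determines $D'$. It follows that $D|_{\tX}=D'$.
\end{proof}

As $\sG$ is split, $Y$ and its boundary components are defined over $\QQ$. Hence so are $\tX$, $\nu$, and the isomorphisms in the lemma.

\subsection{Quantization of the fixed locus}

For any boundary divisor $D$ on $Y$ we have $H^0(Y,\CO(D))=\CC[\sG]_{\Pi(D)}$, where $\Pi(D)$ is saturated by the formula for $v_\eta$. Moreover, $\Pi(D)+\Pi(D')\subset\Pi(D+D')$. Fix an ample $\sigma$-stable boundary divisor $D_0$. By Remark~\ref{rem:lattice}, (Q1) and (Q3), the section ring of $(Y_\Lambda,D_0)$ acts through $\Fr$ on
\[
\bigoplus_{k\geq0}A_{\Pi(D+pkD_0)},
\]
and this module defines a $\Lambda$-flat coherent sheaf $\CA(D)$ on $Y_\Lambda$ with reduction $F_*\CO(D)$.

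Multiplication in $A$ makes $\CA=\CA(0)$ a sheaf of $\CO_{Y_\Lambda}$-algebras and $\CA(D)$ a bimodule. By Nakayama's lemma and flatness, a lift of a local generator of $\CO_{Y_p}(D)$ freely generates $\CA(D)$ on either side. Since $F$ is the identity on points, we regard $\CA/\pi$ simply as $\CO_{Y_p}$.

Let $S$ be the antipode of $A$. Its square acts on weight vectors by powers of $\zeta$, so $S^{2p}=1$ and $S^p\equiv S\pmod\pi$. Therefore $S^p\theta$ is an anti-involution of $A$ that agrees with $\sigma$ both modulo $\pi$ and on the image of $\Fr$. It induces an anti-involution of $\CA$ covering the involution of $Y_\Lambda$. We denote it again by $\sigma$.

\begin{proposition}
\label{prop:module}
There is a $\Lambda$-flat coherent left $\CA$-module $\CM$ with $\CM/\pi\simeq\CO_{\tX_p}$ that is annihilated by the ideal of $\tX_\Lambda$ in $\CO_{Y_\Lambda}$.
\end{proposition}

We construct $\CM$ together with a self-duality, which removes all obstructions and all choices. The use of self-duality to remove obstructions to quantization appears, for Lagrangians in characteristic zero, in Pridham's work~\cite{Pr}. Other quantizations of symmetric spaces come from quantum symmetric pairs~\cite{BS,SZ}; we do not use them.

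\begin{proof}
Put $\CA_j=\CA/\pi^j$, $\CO=\CO_{\tX_p}$ and $c=\codim\tX$. A \emph{lift of level $j$} is a left $\CA_j$-module $M$, flat over $\Lambda/\pi^j$, with an identification $M/\pi=\CO$.

Locally, $\tX_p$ is given by equations $z_1,\ldots,z_c$ with $\sigma z_i=-z_i$. Let $\Omega$ be the exterior algebra on $e_1,\ldots,e_c$. Then $\CO$ is resolved by the Koszul complex $\CA_1\otimes\Omega$ with differential $\sum z_ie_i$. By flatness, every lift of level $j$ is locally resolved by a complex $(\CA_j\otimes\Omega,\partial)$ reducing to the Koszul complex. Conversely, every such complex resolves a lift.

We use the standard deformation theory of modules, on small affine open sets. Extend $\partial$ arbitrarily to a matrix over $\CA_{j+1}$, and write $\partial^2=\pi^jh$. The class
\[
\mathrm{ob}(M)=[h]\in\CExt^2_{Y_p}(\CO,\CO)=\wedge^2\CN
\]
depends only on the isomorphism class of the lift $M$, and it is represented by an operator $\sum f_{ik}e_ie_k$. It vanishes exactly when $M$ extends to level $j+1$. In that case, the isomorphism classes of extensions form a torsor under $\CExt^1_{Y_p}(\CO,\CO)=\CN$, which acts by $\partial\mapsto\partial+\pi^j\sum f_ie_i$. The automorphisms of an extension are the maps $1+\pi^jf$ with $f\in\CO$.

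\emph{Duality.} For a lift $M$ of level $j$ put
\[
\mathbb{D}M=\CA(-E')\otimes_\CA\sigma^*\CExt^c_{\CA_j}(M,\CA_j),
\]
where $\sigma^*$ turns right modules into left ones. The Koszul complex is self-dual and $\CExt^c(\CO,\CA_1)=\det\CN$. So Lemma~\ref{lm:geometry}(3) makes $\mathbb{D}M$ a lift of level $j$. The contravariant functor $\mathbb{D}$ commutes with reduction of the level. At level $j+1$ it takes the endomorphism $\pi^jf$ to $\pi^jf$, because $\sigma$ acts trivially on $\CO$.

Let us compute $\mathbb{D}$ on resolutions. Define a perfect pairing on $\Omega$ by taking the top coefficient of $x^{\mathrm{rev}}y$, where $\mathrm{rev}$ reverses the order of factors. Left multiplication by each $e_i$ is self-adjoint for this pairing. Define $\partial^\dagger$ by the following operations:
\begin{itemize}
\item transpose $\partial$ and apply $\sigma$ to its entries;
\item conjugate by the parity operator of $\Omega$;
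\item conjugate the entries by a local generator of $\CA(-E')$ that corresponds to $z_1\wedge\cdots\wedge z_c$ on $\tX_p$.
\end{itemize}
The last operation is trivial modulo $\pi$. The differential $\partial^\dagger$ again reduces to $\sum z_ie_i$, and it resolves $\mathbb{D}M$. The operation $\dagger$ is additive and reverses products. Over $\CA_{j+1}$ it satisfies
\begin{equation}
\label{eq:signs}
(\pi^jfe_i)^\dagger=-\pi^j\sigma(f)\,e_i,\qquad
(\pi^jfe_ie_k)^\dagger=\pi^j\sigma(f)\,e_ke_i=-\pi^j\sigma(f)\,e_ie_k.
\end{equation}

\emph{Construction.} We build compatible global lifts $M_j$ with isomorphisms of lifts $\phi_j\colon M_j\to\mathbb{D}M_j$, starting from $M_1=\CO$. Suppose that $(M_j,\phi_j)$ is given, and work locally.

By the second formula in~\eqref{eq:signs},
\[
\mathrm{ob}(M_j)=\mathrm{ob}(\mathbb{D}M_j)=-\mathrm{ob}(M_j).
\]
Since $p$ is odd, $M_j$ extends. Through $\phi_j$, the functor $\mathbb{D}$ acts on the torsor of isomorphism classes of extensions. By the first formula in~\eqref{eq:signs}, this action is an affine map with linear part $-1$, so it has a unique fixed point $M_{j+1}$.

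For this class, and only for it, $\phi_j$ extends to an isomorphism $\phi_{j+1}$. The extension is unique up to a factor $1+\pi^jf$. The automorphism $1+\pi^jg$ of $M_{j+1}$ multiplies $\phi_{j+1}$ by $1+2\pi^jg$. Hence the pair $(M_{j+1},\phi_{j+1})$ exists locally and is unique up to a unique isomorphism inducing the identity on $M_j$. The local pairs therefore glue.

\emph{Support.} Near $\tX_p$, the ideal of $\tX_\Lambda$ is generated by functions $z\in\CO_{Y_\Lambda}$ with $\sigma z=-z$. They are central in $\CA$ and annihilate $M_1$. Suppose that $z$ annihilates $M_j$. Then it acts on $M_{j+1}$ as $\pi^jf$ for some $f\in\CO$, and so it acts on $\mathbb{D}M_{j+1}$ as $-\pi^jf$. As $\phi_{j+1}$ commutes with $z$, we get $f=0$.

Thus all the $M_j$ are coherent sheaves on $\tX_\Lambda$. Grothendieck's existence theorem now gives $\CM$, together with its $\CA$-module structure.
\end{proof}

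\begin{proof}[Proof of Proposition~\ref{prop:sym}]
Take $E$ and $d$ as in Lemma~\ref{lm:geometry}. A basis of $\ZZ[\sG]_{\Pi(E)}$ restricts to sections $s_0,\ldots,s_N$ of $L^d$, and these define a morphism $X\to\PP^N$ that is birational onto its image. Lift the reduction of this basis to $A_{\Pi(E)}$, and let $y_0,\ldots,y_N$ be the matrices given by Proposition~\ref{prop:commute}.

The sheaves $\CM_j=\CA(jE)\otimes_\CA\CM$ are coherent on $\tX_\Lambda$ and flat over $\Lambda$, with reductions $F_*\nu^*L^{dj}$. Left multiplication by the $y_i$ gives commuting maps $\CM_j^{\oplus\ell}\to\CM_{j+1}^{\oplus\ell}$.

Since $X$ has rational singularities, $R\nu_*\CO_{\tX_p}=\CO_{X_p}$ for large $p$. It follows that $\nu_*\CM_j$ is flat over $\Lambda$ with reduction $F_*L^{dj}$. So the sheaves $\CK_j=\nu_*\CM_j^{\oplus\ell}$ form a matrix lift, and Proposition~\ref{prop:crit} completes the proof.
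\end{proof}

\begin{remark}
Several questions remain open. In the Hermitian case, a line bundle that is not torsion on the open orbit does not come from a compactification of $\sG$, and our argument does not cover it. We also do not know whether every projective spherical variety has Ulrich sheaves for all polarizations; by Proposition~\ref{prop:crit}, it would be enough to construct matrix lifts. Finally, our sheaves have very large rank and need not be equivariant. So the construction does not decide whether the isotropic Grassmannians excluded in~\cite{Fo} carry equivariant Ulrich bundles that are not irreducible.
\end{remark}

\begin{thebibliography}{99}

\bibitem{An} C.~Anghel, \emph{Smooth counterexamples to the Eisenbud--Schreyer--Weyman Ulrich existence problem}, arXiv:2609.02718.

\bibitem{BMM} E.~Ballico, F.~Malaspina, S.~Mondal, \emph{ACM bundles on varieties of maximal Albanese dimension}, arXiv:2612.09578.

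\bibitem{BS} H.~Bao, J.~Song, \emph{Dual canonical bases and embeddings of symmetric spaces}, arXiv:2505.01173.

\bibitem{BRW} W.~Bruns, T.~R\"omer, A.~Wiebe, \emph{Initial algebras of determinantal rings, Cohen--Macaulay and Ulrich ideals}, Michigan Math. J. 53 (2005).

\bibitem{CCHMW} I.~Coskun, L.~Costa, J.~Huizenga, R.~M.~Mir\'o-Roig, M.~Woolf, \emph{Ulrich Schur bundles on flag varieties}, J. Algebra 474 (2017).

\bibitem{CM} L.~Costa, R.~M.~Mir\'o-Roig, \emph{$GL(V)$-invariant Ulrich bundles on Grassmannians}, Math. Ann. 361 (2015).

\bibitem{DL} C.~De~Concini, V.~Lyubashenko, \emph{Quantum function algebra at roots of $1$}, Adv. Math. 108 (1994).

\bibitem{DP} C.~De~Concini, C.~Procesi, \emph{Complete symmetric varieties}, in: Invariant theory, Lecture Notes in Math. 996, Springer, 1983.

\bibitem{DW} H.~Derksen, J.~Weyman, \emph{Semi-invariants of quivers and saturation for Littlewood--Richardson coefficients}, J. Amer. Math. Soc. 13 (2000).

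\bibitem{ES03} D.~Eisenbud, F.-O.~Schreyer, \emph{Resultants and Chow forms via exterior syzygies}, with an appendix by J.~Weyman, J. Amer. Math. Soc. 16 (2003).

\bibitem{ES09} D.~Eisenbud, F.-O.~Schreyer, \emph{Betti numbers of graded modules and cohomology of vector bundles}, J. Amer. Math. Soc. 22 (2009).

\bibitem{ES11} D.~Eisenbud, F.-O.~Schreyer, \emph{Boij--S\"oderberg theory}, in: Combinatorial aspects of commutative algebra and algebraic geometry, Abel Symp. 6, Springer, 2011.

\bibitem{FN} X.~Fang, Y.~Nakayama, \emph{Homogeneous Ulrich bundles on isotropic flag varieties}, arXiv:2410.10388.

\bibitem{Fo} A.~Fonarev, \emph{Irreducible Ulrich bundles on isotropic Grassmannians}, arXiv:1604.01612.

\bibitem{HUB} J.~Herzog, B.~Ulrich, J.~Backelin, \emph{Linear maximal Cohen--Macaulay modules over strict complete intersections}, J. Pure Appl. Algebra 71 (1991).

\bibitem{IMW} S.~Iyengar, L.~Ma, M.~Walker, \emph{Lim Ulrich sequences and Boij--S\"oderberg cones of sheaves on projective varieties}, Forum Math. Sigma 11 (2023).

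\bibitem{Ki} A.~King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994).

\bibitem{LP} K.-S.~Lee, K.-D.~Park, \emph{Equivariant Ulrich bundles on exceptional homogeneous varieties}, arXiv:1712.07554.

\bibitem{Lo} A.~F.~Lopez, \emph{On the existence of smooth varieties of any dimension carrying no Ulrich bundles for some very ample line bundle}, arXiv:2609.06678.

\bibitem{Lu93} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem{Lu09} G.~Lusztig, \emph{Study of a $\mathbf{Z}$-form of the coordinate ring of a reductive group}, J. Amer. Math. Soc. 22 (2009).

\bibitem{Ma} S.~Majid, \emph{Foundations of quantum group theory}, Cambridge University Press, 1995.

\bibitem{Pi} J.~Pine, \emph{Existence of Ulrich bundles on polarized surfaces and weakly Ulrich bundles on polarized varieties in positive characteristic}, arXiv:2610.28456.

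\bibitem{Pr} J.~P.~Pridham, \emph{Quantisation of derived Lagrangians}, arXiv:1607.01000.

\bibitem{Ri} R.~W.~Richardson, \emph{Orbits, invariants, and representations associated to involutions of reductive groups}, Invent. Math. 66 (1982).

\bibitem{SZ} J.~Song, W.~Zhang, \emph{Quantum symmetric spaces at roots of $1$}, arXiv:2610.25624.

\bibitem{Ti} D.~Timashev, \emph{Homogeneous spaces and equivariant embeddings}, Encyclopaedia Math. Sci. 138, Springer, 2011.

\bibitem{Vu} T.~Vust, \emph{Plongements d'espaces sym\'etriques alg\'ebriques: une classification}, Ann. Scuola Norm. Sup. Pisa 17 (1990).

\end{thebibliography}

\end{document}
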